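\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\title[The Dirac vacuum at fixed magnetic flux]{Constant magnetic fields minimize the energy of the Dirac vacuum at fixed flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

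\begin{document}

\begin{abstract}
We prove that, among periodic magnetic fields with a given mean in dimension two or three, the constant field is the unique minimizer of the heat trace of the Pauli operator. It therefore minimizes the energy of the Dirac vacuum, which answers for fermions a question raised by Cangemi, D'Hoker and Dunne in 1995. We deduce that the Pauli--Villars vacuum energy $\Gamma$-converges to the Euler--Heisenberg functional, and we derive nonlinear magnetostatics for sources of arbitrary strength. A partial result is given for spin zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A magnetic field polarizes the Dirac vacuum and changes its energy. For constant fields this energy is explicit~\cite{HE,Schwinger}. For other fields it is a nonlinear and nonlocal functional, and one may wonder whether the vacuum gains energy by distributing a given flux unevenly. We show that it never does.

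Let $d\in\{2,3\}$, and let $B=\curl A$ be a smooth bounded magnetic field on $\R^d$. The charge is absorbed in $A$, and for $d=2$ the field points along the third axis. On $L^2(\R^d,\C^2)$ we consider
\[
D:=\sum_{j=1}^d\sigma_j(-\ri\partial_j-A_j),\qquad D^2=H-\sigma\cdot B,\qquad H:=(-\ri\nabla-A)^2,
\]
and the gauge invariant density
\[
p_t[B](x):=\tr_{\C^2}\re^{-tD^2}(x,x).
\]
For a constant field $b$, each Landau level has density $|b|/2\pi$ (see for instance~\cite[Proposition 2.1]{GLM}), and $p_t[b]$ equals
\[
h_t(b):=\frac{2}{(4\pi t)^{d/2}}\;t|b|\coth(t|b|).
\]
If $B$ is periodic and $\langle\cdot\rangle$ denotes the mean over a cell, the vacuum energy per unit volume of a four-component Dirac field is
\begin{equation}\label{eq:evac}
e_{\rm vac}(B):=\int_0^\infty w(t)\big(\langle p_t[B]\rangle-h_t(0)\big)\rd t,
\end{equation}
where
\[
w(t):=\frac{\re^{-tm^2}}{2\sqrt\pi\,t^{3/2}}\quad(d=2),\qquad
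w(t):=\frac{\sum_{j=0}^2c_j\re^{-tm_j^2}}{2\sqrt\pi\,t^{3/2}}\quad(d=3).
\]
For $d=2$ any mass $m\ge0$ is allowed. For $d=3$ we use the Pauli--Villars regularization: $0<m_0<m_1<m_2$, $c_0=1$ and $\sum c_j=\sum c_jm_j^2=0$. The sum in $w$ is then $O(t^2)$ near $0$, and it is a positive multiple of a second divided difference of $\lambda\mapsto\re^{-t\lambda}$. So $w>0$ in both cases.

Cangemi, D'Hoker and Dunne~\cite{CDD1} found that, for $d=2$, the first gradient correction to $e_{\rm vac}$ is negative. They suggested that constant fields are unstable. In~\cite{CDD2} they noted that perturbations of long wavelength do not lower the energy when the flux is conserved, and they found no gain within an exactly solvable family. They left open whether some inhomogeneous field minimizes the energy at fixed flux. The problem was later examined by heat kernel expansions~\cite{DG} and numerically for radial fields~\cite{Pas}. The nonperturbative estimates we know of are the comparison of fermion determinants with the field-free one~\cite{BFS} and Fry's bounds for fields of finite flux~\cite{Fry}. They do not identify the minimizer at a nonzero mean field.

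In Theorem~\ref{th:main} we prove that, for every smooth periodic field in dimension two or three and every $t>0$,
\begin{equation}\label{eq:main}
\boxed{\ \langle p_t[B]\rangle\ \ge\ h_t(\langle B\rangle),\quad\text{with equality only if $B$ is constant.}\ }
\end{equation}
Hence $e_{\rm vac}(B)>e_{\rm vac}(\langle B\rangle)$ for all nonconstant $B$. There is no condition on the size, the direction or the period of the field, and the flux need not be rational. Compactly supported perturbations are treated in Proposition~\ref{prop:compact}. The borderline case $\langle B\rangle=0$ is the potential-free case of the paramagnetic inequality proposed in~\cite{HSS}, which fails for general potentials~\cite{AS}. Our concern is the exact dependence on a nonzero mean.

This dependence has a consequence for self-consistent fields in $\R^3$. Gravejat, Hainzl, Lewin and S\'er\'e~\cite{GHLS} defined the Pauli--Villars energy $\cF(B)$ for $B\in L^2$, and constructed the polarized vacuum for weak sources. Gravejat, Lewin and S\'er\'e~\cite{GLS} proved that $\eps^3\cF(B(\eps\,\cdot))$ tends to the Euler--Heisenberg energy of $B$ when $B$ is fixed and regular. This does not determine the limit of the minimization problem, because low-energy fields might oscillate at the Compton scale. Inequality~\eqref{eq:main} shows that such oscillations gain nothing. In Theorem~\ref{th:gamma} we obtain $\Gamma$-convergence, together with strong convergence of almost minimizers, for every charge and every source of finite energy.

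The proof of~\eqref{eq:main} has two ingredients. The first is a pair of traces which depend only on $\langle B\rangle$. They are components of the Chern character of Quillen~\cite{Quillen} and of Jaffe, Lesniewski and Osterwalder~\cite{JLO}, and we compute them directly. Estimating such traces by H\"older's inequality is an idea of Getzler and Szenes~\cite{GS}. The second ingredient is a refinement of that estimate which separates the two spin populations, although spin is not conserved, and which is exact for Landau levels.

Section~\ref{sec:identities} contains the two trace identities, and Section~\ref{sec:reduction} the proof of~\eqref{eq:main}. Non-periodic fields and the Euler--Heisenberg limit are the subject of Section~\ref{sec:nonperiodic}. The question of~\cite{CDD2} was also asked for spin zero. In Section~\ref{sec:bosons} we answer it when $m^2\ge|\langle B\rangle|/2$; the case of lighter bosons remains open.

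\section{Two identities for periodic fields}\label{sec:identities}

From now on $d=3$, unless stated otherwise. A planar field can be seen as a field on $\R^3$ which is independent of $x_3$. This adds $-\partial_3^2$ to $D^2$, and multiplies both $p_t$ and $h_t$ by $(4\pi t)^{-1/2}$.

\subsection{The heat kernel}
The operator $D$ and its powers are essentially self-adjoint on $C_c^\infty$, and $\re^{\ri sD}$ propagates supports with speed one~\cite{Chernoff}. We set
\[
\kappa_t:=(4\pi t)^{-3/2},\qquad k_t(x):=\kappa_t\,\re^{-|x|^2/4t}.
\]
The Feynman--Kac--It\^o formula~\cite{Simon} for $H$ and the Dyson series in $\sigma\cdot B$ give
\begin{equation}\label{eq:FK}
\re^{-tD^2}(x,y)=k_t(x-y)\,\mathbb E\Big[\re^{\ri\int A(\omega)\circ\mathrm d\omega}\,U(\omega)\Big].
\end{equation}
Here $\omega$ is a Brownian bridge from $y$ to $x$, and $U$ is the time-ordered exponential of $\int_0^t\sigma\cdot B(\omega_s)\rd s$. In particular $p_t[B]\le2\kappa_t\re^{t\|B\|_\infty}$. Without the factor $U$ one gets the diamagnetic inequality $|\re^{-tH}(x,y)|\le k_t(x-y)$.

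\subsection{The trace per unit volume}
Let $B$ be smooth and periodic, with cell $Q$ and mean $b$. For each period $y$, the difference $A(\cdot-y)-A$ is a gradient. So the translation by $y$, followed by a suitable gauge transformation, commutes with $-\ri\nabla-A$. Let $\cM$ be the von Neumann algebra of the bounded operators on $L^2(\R^3,\C^2)$ which commute with these magnetic translations. It contains the $\sigma_j$ and the bounded functions of $D$. For $0\le T\in\cM$, put
\[
\tau(T):=|Q|^{-1}\Tr(\1_QT\1_Q).
\]
For any $T\in\cM$, the operators $\1_{Q+y}T\1_Q$ and $\1_QT\1_{Q-y}$ are unitarily equivalent. Summing their squared Hilbert--Schmidt norms over $y$ gives $\tau(T^*T)=\tau(TT^*)$. Thus $\tau$ is a faithful normal trace, and it is semifinite since $\tau(\re^{-tD^2})<\infty$.

We write $\|T\|_p:=\tau(|T|^p)^{1/p}$. We use H\"older's inequality for these norms, and the fact that $\|T\|_p$ is the $L^p$ norm of the singular value function of $T$, which is monotone on positive operators~\cite{FK}.

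Set $\varrho:=\re^{-tD^2}$ and $Z(t):=\tau(\varrho)=\langle p_t[B]\rangle$. The function $Z$ is nonincreasing, so $Z(t)\le C(1+t^{-3/2})$. In~\eqref{eq:FK} with $x=y$, the phase tends to $1$ in probability as $t\to0$, and $U=1+\int_0^t\sigma\cdot B(\omega_s)\rd s+O(t^2)$. By dominated convergence,
\begin{equation}\label{eq:smallt}
Z(t)=2\kappa_t(1+o(1)),\qquad \tau(\sigma_j\varrho)=2\kappa_t\,t\,(b_j+o(1))\qquad(t\to0).
\end{equation}

\subsection{The identities}
Let $\Delta:=\{s\in[0,1]^3:\ s_1+s_2+s_3=1\}$, with the measure $\mathrm ds=\mathrm ds_1\mathrm ds_2$ of mass $1/2$. We define
\[
J(t):=\frac1{3\ri}\sum_{j,k,l}\epsilon_{jkl}\int_\Delta\tau\big(\sigma_j\varrho^{s_1}\sigma_k\varrho^{s_2}\sigma_l\varrho^{s_3}\big)\rd s .
\]
Each trace is bounded by $Z(t)$, by H\"older's inequality, and $J$ is continuous on $(0,\infty)$.

\begin{proposition}\label{prop:identities}
For all $t>0$ and $j\in\{1,2,3\}$,
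\begin{equation}\label{eq:identities}
\tau(\sigma_j\varrho)=2\kappa_t\,t\,b_j\qquad\text{and}\qquad J(t)=2\kappa_t .
\end{equation}
\end{proposition}

\begin{proof}
For $z>0$, let $R:=(D^2+z)^{-1}=\int_0^\infty\re^{-zt}\re^{-tD^2}\rd t$. The integral converges in $\|\cdot\|_p$ for $p>3/2$, and $DR$ is bounded.

Conjugation by $\re^{\ri q\cdot x}$, with $q\in\R^3$, preserves $\cM$, $\tau$ and the $\sigma_j$, and it replaces $D$ by $D+\sigma\cdot q$. Hence the trace of a product of Pauli matrices and of functions of $D+\sigma\cdot q$ is independent of $q$. Let $\delta_j$ be the derivative in $q_j$ at $q=0$. By the resolvent formula, $DR$ is differentiable in operator norm, $R$ is differentiable in $\|\cdot\|_2$, and
\[
\delta_jR=-DR\,\sigma_jR-R\,\sigma_jDR .
\]
All the products below contain two factors of finite $\|\cdot\|_2$ norm, the other factors being bounded. This justifies the differentiations and the use of cyclicity.

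Put $M(z):=\tau(\sigma_jR^3)$. Since $D^2R=1-zR$, we have
\[
0=\delta_j\tau(DR^3)=\tau\big(\sigma_j(R^3-6D^2R^4)\big)=-5M-2zM'.
\]
So $M$ is a multiple of $z^{-5/2}$. It is also the Laplace transform of $\frac12t^2\tau(\sigma_j\varrho)$. Thus $\tau(\sigma_j\varrho)$ is a multiple of $t^{-1/2}$, and~\eqref{eq:smallt} gives the first identity.

For the second one, we introduce the cyclically invariant form
\[
[X,Y,W]:=\sum_{j,k,l}\epsilon_{jkl}\,\tau(\sigma_jX\sigma_kY\sigma_lW).
\]
The operator $S:=DR^2$ satisfies
\[
\delta_jS=R\sigma_jR-DR\,\sigma_jS-R\,\sigma_jDS-DS\,\sigma_jR-S\,\sigma_jDR .
\]
Therefore
\begin{align*}
0&=\sum_{j,k,l}\epsilon_{jkl}\,\delta_j\tau(S\sigma_kR\sigma_l)\\
&=[R,R,R]-[S,R,DR]-[DS,R,R]-[R,R,DS]-[DR,R,S]\\
&\qquad+[DR,R,S]+[R,DR,S]\\
&=[R,R,R]-2[DS,R,R].
\end{align*}
As $DS=R-zR^2$, the function $N(z):=[R,R,R]$ solves $N=-\frac23zN'$, and is a multiple of $z^{-3/2}$. It is the Laplace transform of $3\ri\,t^2J(t)$, so $J$ is a multiple of $t^{-3/2}$.

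To find the constant, note that $\sigma_jD^2-D^2\sigma_j$ has norm at most $2\|B\|_\infty$. Duhamel's formula and H\"older's inequality give
\[
\|\sigma_j\varrho^s-\varrho^s\sigma_j\|_{1/s}\le2ts\|B\|_\infty Z(t)^s .
\]
We move the three Pauli matrices in $J$ next to each other and use $\sum\epsilon_{jkl}\sigma_j\sigma_k\sigma_l=6\ri$. This yields $J(t)=(1+O(t))Z(t)$, and~\eqref{eq:smallt} concludes the proof.
\end{proof}

\section{Reduction to the spin populations, and applications}\label{sec:reduction}

\subsection{A trace inequality}
The next statement would be H\"older's inequality if $P$ commuted with $\varrho$.

\begin{proposition}\label{prop:holder}
Let $P\in\cM$ be an orthogonal projection, let $s\in\Delta$ have positive entries, and let $X=PXP\in\cM$ be nonnegative with $\|X\|_{1/s_2}<\infty$. Then
\[
\operatorname{Re}\tau\big(X\varrho^{s_3}(2P-1)\varrho^{s_1}\big)\le\tau(P\varrho)^{1-s_2}\,\|X\|_{1/s_2}.
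\]
\end{proposition}

\begin{proof}
Put $G_r:=P\varrho^rP$. Hansen's inequality~\cite{Hansen} for the operator monotone function $\lambda\mapsto\lambda^r$ states that $G_r\le(P\varrho P)^r$ for $0<r\le1$. Hence
\begin{equation}\label{eq:hansen}
\|G_r\|_{1/r}\le\tau(P\varrho)^r,
\end{equation}
and this also holds for $r=0$. Let $u:=\max(s_1,s_3)$, $v:=\min(s_1,s_3)$, and
\[
Y:=\varrho^{(u+v)/2}P-\varrho^{(u-v)/2}G_v .
\]
Expanding $Y^*Y\ge0$, we find
\[
G_uG_v+G_vG_u-G_{u+v}\le G_vG_{u-v}G_v .
\]
The left side is the self-adjoint part of $P\varrho^{s_3}(2P-1)\varrho^{s_1}P$. So the quantity to be estimated is at most $\tau(XG_vG_{u-v}G_v)$. Since $v+(u-v)+v=1-s_2$, the result follows from H\"older's inequality and~\eqref{eq:hansen}.
\end{proof}

\subsection{Minimality of the constant field}

\begin{theorem}\label{th:main}
Let $d\in\{2,3\}$, and let $B$ be a smooth periodic magnetic field on $\R^d$ with mean $b$. Then, for all $t>0$,
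\[
\langle p_t[B]\rangle\ge h_t(b).
\]
If equality holds for one $t$, then $B$ is constant. In particular, $b$ is the unique minimizer of $e_{\rm vac}$ among such fields.
\end{theorem}

\begin{proof}
It is enough to treat $d=3$. After a rotation, $b=(0,0,|b|)$. We set
\[
P_\pm:=\tfrac12(1\pm\sigma_3),\qquad\sigma_\pm:=\tfrac12(\sigma_1\pm\ri\sigma_2),\qquad a_\pm:=\tau(P_\pm\varrho)>0,
\]
and $X_\pm:=\sigma_\pm\varrho^{s_2}\sigma_\mp$. Then $X_\pm=P_\pm X_\pm P_\pm\ge0$ and, by~\eqref{eq:hansen},
\begin{equation}\label{eq:X}
\|X_\pm\|_{1/s_2}=\|P_\mp\varrho^{s_2}P_\mp\|_{1/s_2}\le a_\mp^{s_2}.
\end{equation}
By cyclicity, the sum defining $J$ is three times its part with $j=3$. Moreover,
\[
\sigma_1\varrho^{s_2}\sigma_2-\sigma_2\varrho^{s_2}\sigma_1=2\ri(X_+-X_-)\qquad\text{and}\qquad\pm\sigma_3=2P_\pm-1 .
\]
It follows that
\begin{equation}\label{eq:J}
J(t)=2\sum_\pm\int_\Delta\tau\big(X_\pm\varrho^{s_3}(2P_\pm-1)\varrho^{s_1}\big)\rd s .
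\end{equation}
We take real parts, and apply Propositions~\ref{prop:identities} and~\ref{prop:holder} together with~\eqref{eq:X}:
\begin{equation}\label{eq:logmean}
\kappa_t\le\int_0^1(1-r)\big(a_+^{1-r}a_-^r+a_-^{1-r}a_+^r\big)\rd r=\int_0^1a_+^{1-r}a_-^r\rd r .
\end{equation}
We also know from~\eqref{eq:identities} that $a_+-a_-=2\kappa_tt|b|$. If $b=0$, then~\eqref{eq:logmean} reads $Z(t)\ge2\kappa_t$. Otherwise its right side is $(a_+-a_-)/\log(a_+/a_-)$, so that $\log(a_+/a_-)\le2t|b|$. Thus
\[
Z(t)=(a_+-a_-)\coth\Big(\frac12\log\frac{a_+}{a_-}\Big)\ge2\kappa_t\,t|b|\coth(t|b|).
\]

Suppose that $Z(t)=h_t(b)$. Then~\eqref{eq:logmean} is an equality, and so is~\eqref{eq:X} for almost every $s_2=r$. Take such an $r>1/2$. The operators $G:=P_-\varrho^rP_-$ and $G':=(P_-\varrho P_-)^r$ satisfy $0\le G\le G'$ and $\|G\|_{1/r}=\|G'\|_{1/r}$. They have the same singular value function, hence $\tau(G^2)=\tau(G'^2)<\infty$, and
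\[
\tau\big((G'-G)^2\big)\le\tau\big((G'-G)(G'+G)\big)=0 .
\]
Letting $r\to1/2$, we obtain $(P_-\varrho^{1/2}P_-)^2=P_-\varrho P_-$, which means $P_+\varrho^{1/2}P_-=0$. So $\sigma_3$ commutes with $D^2$, and $B_1=B_2=0$.

We can now write $\varrho=\varrho_+\oplus\varrho_-$ with $\varrho_\pm:=\re^{-t(H\mp B_3)}$. If $\tau_0$ is the trace per unit volume of scalar operators, \eqref{eq:J} becomes
\begin{equation}\label{eq:Jdiag}
J(t)=2\int_0^1\tau_0(\varrho_+^{1-r}\varrho_-^r)\rd r .
\end{equation}
The integrand is continuous on $(0,1)$ and at most $a_+^{1-r}a_-^r$, so it equals this bound. At $r=1/2$ this is the case of equality in the Cauchy--Schwarz inequality. Hence $\varrho_+$ is a multiple of $\varrho_-$, and $B_3$ is constant.

The last assertion follows from $w>0$. The integral~\eqref{eq:evac} is finite, since $\langle p_t[B]\rangle-h_t(0)$ is bounded for $t\ge1$ and is $O(t^{2-d/2})$ by~\eqref{eq:upper} below.
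\end{proof}

\begin{remark}
The conclusion persists if the Maxwell energy is added to $e_{\rm vac}$ with any nonnegative coefficient, because $\langle|B|^2\rangle\ge|b|^2$. The constant field is therefore the minimizer for every value of the charge.
\end{remark}

\section{Non-periodic fields and the Euler--Heisenberg limit}\label{sec:nonperiodic}

\subsection{Some properties of the density $p_t$}
We need two estimates which involve no derivative of the field.

\begin{proposition}\label{prop:local}
There are nonnegative functions $K_t,\widetilde K\in L^1(\R^3)$, with $\int K_t=C\sqrt t$, such that the following holds for all smooth bounded magnetic fields $B,B'$. First,
\begin{equation}\label{eq:upper}
0\le p_t[B]\le h_t(0)+K_t*|B|^2 .
\end{equation}
Second, if $B=B'$ in the ball of center $x$ and radius $r$, then
\begin{equation}\label{eq:locality}
\big|p_t[B](x)-p_t[B'](x)\big|\le\frac{C_t}{(1+r)^4}\Big(1+\widetilde K*\big(|B|^2+|B'|^2\big)(x)\Big),
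\end{equation}
where $C_t$ depends only on $t$.
\end{proposition}

\begin{proof}
With $V:=\sigma\cdot B$, Duhamel's formula gives
\begin{align*}
\re^{-tD^2}={}&\re^{-tH}+\int_0^t\re^{-sH}V\re^{-(t-s)H}\rd s\\
&+\iint_{s+s'<t}\re^{-sH}V\re^{-(t-s-s')D^2}V\re^{-s'H}\rd s\rd s'.
\end{align*}
We take the $\C^2$ trace of the kernels at $(x,x)$. By the diamagnetic inequality, the first term contributes at most $h_t(0)$. The second contributes $0$. Since $D^2\ge0$, the third contributes at most
\[
2\Big(\int_0^t\|B\,k_s(\cdot-x)\|_{L^2}\rd s\Big)^2\le8t^{1/4}\int_0^ts^{3/4}\,(k_s^2*|B|^2)(x)\rd s .
\]
This defines $K_t$, and $\int k_s^2=(8\pi s)^{-3/2}$ gives its integral.

Put $\widetilde K:=\int_0^\infty s\re^{-s}K_s\rd s$. By~\eqref{eq:upper}, the density of $(D^2+1)^{-2}=\int_0^\infty s\re^{-s}\re^{-sD^2}\rd s$ is at most $C+\widetilde K*|B|^2$. As in~\cite{CGT}, we cut off the Fourier transform of the Gaussian to write $\re^{-t\lambda^2}=u_r(\lambda)+v_r(\lambda)$. Here $u_r$ and $v_r$ are real Schwartz functions, $\widehat{u_r}$ is supported in $[-r/2,r/2]$, and
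\[
|v_r(\lambda)|\le C_t(1+r)^{-4}(1+\lambda^2)^{-2}.
\]
For $r\le1$ we simply take $u_r=0$. Choose potentials for $B$ and $B'$ which agree in the ball of radius $3r/4$ around $x$. By finite speed of propagation, the two operators $u_r(D)$ have the same density near $x$. The densities of the two operators $v_r(D)$ are bounded by the right side of~\eqref{eq:locality}.
\end{proof}

\begin{proposition}\label{prop:compact}
Let $d\in\{2,3\}$, let $b$ be constant, and let $B$ be a smooth compactly supported magnetic field on $\R^d$. Then $p_t[b+B]-h_t(b)$ is integrable, and
\[
\int_{\R^d}\big(p_t[b+B]-h_t(b)\big)\ge\nabla h_t(b)\cdot\int_{\R^d}B .
\]
The left side is thus nonnegative if $\int B=0$, or if $b=0$.
\end{proposition}

\begin{proof}
By~\eqref{eq:locality}, the integrand is $O(|x|^{-4})$. For large $L$, let $B_L$ be the $L\Z^d$-periodization of $B$. It agrees with $B$ within distance $L/4$ of $Q_L:=[-L/2,L/2]^d$. So~\eqref{eq:locality} and Theorem~\ref{th:main} give
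\[
\int_{Q_L}p_t[b+B]\ge L^d\,h_t\Big(b+L^{-d}\int B\Big)-CL^{d-4}.
\]
We subtract $L^dh_t(b)$ and let $L\to\infty$.
\end{proof}

\subsection{Lower semicontinuity}
Let $L^2_{\rm div}$ be the space of divergence-free fields in $L^2(\R^3,\R^3)$. It has the dense subspace
\[
\cD:=\{\curl A:\ A\in C_c^\infty(\R^3,\R^3),\ \operatorname{div}A=0\}.
\]
For $B\in\cD$ we put $\Theta_t(B):=\int(p_t[B]-h_t(0))$. The last two propositions show that
\begin{equation}\label{eq:Theta}
0\le\Theta_t(B)\le C\sqrt t\,\|B\|_{L^2}^2 .
\end{equation}
Theorem~\ref{th:main} is a nonlocal form of quasiconvexity, and the next proof follows the scheme that goes back to Morrey~\cite{Morrey}.

\begin{proposition}\label{prop:lsc}
Let $\eps_n\to0$, and let $B_n\in\cD$ converge weakly to $B$ in $L^2$. Then, for all $t>0$,
\[
\liminf_{n\to\infty}\ \eps_n^3\,\Theta_t\big(B_n(\eps_n\cdot)\big)\ge\int_{\R^3}\big(h_t(B(x))-h_t(0)\big)\rd x .
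\]
\end{proposition}

\begin{proof}
We fix $t$, write $h:=h_t$, and set $p^n[F](x):=p_t[F(\eps_n\cdot)](x/\eps_n)$ for any field $F$. The quantity to be estimated is $\int(p^n[B_n]-h(0))$. Proposition~\ref{prop:local} holds for $p^n$, with $r$ replaced by $r/\eps_n$ and each kernel $K$ replaced by $\eps_n^{-3}K(\cdot/\eps_n)$. These kernels have fixed mass and concentrate at the origin.

Let $A_n\in C_c^\infty$ be the divergence-free potential of $B_n$, so that $\|\nabla A_n\|_{L^2}=\|B_n\|_{L^2}$. We pass to a subsequence which realizes the lower limit. We may assume that $A_n\to A$ in $L^2_{\rm loc}$, where $A\in L^6$, $\nabla A\in L^2$ and $\curl A=B$. We may also assume that $|B_n|^2\mathrm dx$ converges vaguely to a finite measure $\mu$.

\medskip
\noindent\emph{Step 1: one cube.}
Let $Q$ be a cube of side $\ell$, and let $0<\delta<1/4$. We write $\theta Q$ for the concentric cube of side $\theta\ell$, and $S_Q$ for the closure of $Q\setminus(1-3\delta)Q$. Let $a_Q$ be the affine map with the same mean and the same mean gradient on $Q$ as $A$. Then $b_Q:=\curl a_Q$ is the mean of $B$ on $Q$.

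Choose a smooth $0\le\eta\le1$, supported in the interior of $Q$, with $\eta=1$ on $(1-\delta)Q$ and $|\nabla\eta|\le C/(\delta\ell)$. Let $\widetilde B_n$ be the periodic extension from $Q$ of
\[
\curl\big(a_Q+\eta(A_n-a_Q)\big)=(1-\eta)b_Q+\eta B_n+\nabla\eta\times(A_n-a_Q).
\]
This field is smooth and has mean $b_Q$, and its norm in $L^2(Q)$ is bounded in $n$. Theorem~\ref{th:main} gives $\int_Qp^n[\widetilde B_n]\ge|Q|h(b_Q)$. On $(1-2\delta)Q$ we compare $p^n[\widetilde B_n]$ with $p^n[B_n]$ by~\eqref{eq:locality}, and on the rest of $Q$ we use~\eqref{eq:upper}. Since $p^n[B_n]\ge0$, we get
\[
|Q|h(b_Q)\le\int_Qp^n[B_n]+C\delta|Q|+C\int_{S_Q}|\widetilde B_n|^2+o(1).
\]
Poincar\'e's inequality for $A-a_Q$ now gives
\begin{align*}
\liminf_n\int_Qp^n[B_n]\ge{}&|Q|h(b_Q)-C\delta|Q|(1+|b_Q|^2)\\
&-C\mu(S_Q)-\frac C{\delta^2}\int_Q|\nabla A-\nabla a_Q|^2 .
\end{align*}

\noindent\emph{Step 2: a large ball.}
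Let $\Omega:=\{|x|<3R\}$. We sum the last inequality over the cubes contained in $\Omega$ of a grid of mesh $\ell$. By averaging over the translates of the grid, we can choose it so that $\sum_Q\mu(S_Q)\le9\delta\,\mu(\R^3)$. Also, $\sum_Q|Q||b_Q|^2\le\|B\|_{L^2}^2$. As $\ell\to0$, the averages of $\nabla A$ over the cubes converge to $\nabla A$ in $L^2$, uniformly in the position of the grid. The function $h$ is Lipschitz. Letting $\ell\to0$ and then $\delta\to0$, we find
\begin{equation}\label{eq:inside}
\liminf_n\int_\Omega\big(p^n[B_n]-h(0)\big)\ge\int_\Omega\big(h(B)-h(0)\big).
\end{equation}

\noindent\emph{Step 3: the exterior.}
Let $0\le\chi\le1$ be smooth, with $\chi=0$ for $|x|\le R$, $\chi=1$ for $|x|\ge2R$, and $|\nabla\chi|\le C/R$. The fields $B_n':=\curl(\chi A_n)$ are bounded in $L^2$. By~\eqref{eq:locality} with $r=|x|-2R$,
\[
\int_{\Omega^c}\big|p^n[B_n]-p^n[B_n']\big|\to0 .
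\]
Proposition~\ref{prop:compact} with $b=0$, followed by~\eqref{eq:upper}, gives
\[
\int_{\Omega^c}\big(p^n[B_n']-h(0)\big)\ge-\int_\Omega\big(p^n[B_n']-h(0)\big)\ge-C\int_{|x|\le4R}|B_n'|^2+o(1).
\]
By H\"older's inequality, the upper limit of the last integral is at most
\[
C\mu(\{|x|\ge R\})+C\|A\|^2_{L^6(|x|\ge R)},
\]
which tends to $0$ as $R\to\infty$. Together with~\eqref{eq:inside}, this proves the claim.
\end{proof}

\subsection{Nonlinear magnetostatics}
We use two known results.
\begin{enumerate}
\item[(a)] For $B\in\cD$, in the divergence-free gauge, the operator
\[
T:=\int_0^\infty w(t)\big(\re^{-tD^2}-\re^{-tD_0^2}\big)\rd t,\qquad D_0:=-\ri\sigma\cdot\nabla,
\]
is trace class. The vacuum energy $\cF(B):=\Tr T$ extends continuously to $L^2_{\rm div}$. See~\cite{GHLS} and~\cite[Theorem 1 and Section 2.4]{GLS}.
\item[(b)] Put $\cF_\eps(B):=\eps^3\cF(B(\eps\,\cdot))$ and $\cF_0(B):=\int f(|B|)$, where
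\[
f(r):=\frac1{8\pi^2}\int_0^\infty\Big(\sum_{j=0}^2c_j\re^{-tm_j^2}\Big)\big(tr\coth(tr)-1\big)\frac{\mathrm dt}{t^3}.
\]
Then $\cF_\eps(B)\to\cF_0(B)$ for each fixed $B\in\cD$ \cite[Theorem 2]{GLS}.
\end{enumerate}
The Euler--Heisenberg function $f$ satisfies $f(|b|)=e_{\rm vac}(b)$. It is convex, and $0\le f'(r)\le Cr$.

Let $e>0$ be the charge, and let $B_{\rm ext}\in L^2_{\rm div}$ be the classical field of an external current. Up to a constant, the total magnetostatic energy is
\[
\cE_\eps(B):=\cF_\eps(eB)+\frac1{8\pi}\int_{\R^3}|B-B_{\rm ext}|^2,\qquad\eps\ge0 .
\]
The functional $\cE_0$ is continuous, coercive and strictly convex on $L^2_{\rm div}$. Its minimizer $B_*$ is the unique solution in this space of
\begin{equation}\label{eq:maxwell}
\curl\Big(B_*+4\pi e\,f'(e|B_*|)\frac{B_*}{|B_*|}\Big)=\curl B_{\rm ext}.
\end{equation}

\begin{theorem}\label{th:gamma}
The following holds in $L^2_{\rm div}$ as $\eps\to0$.
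\begin{enumerate}
\item[(i)] If $B_\eps\to B$ weakly, then $\liminf\cF_\eps(B_\eps)\ge\cF_0(B)$.
\item[(ii)] Every $B$ is the strong limit of fields $B_\eps$ with $\cF_\eps(B_\eps)\to\cF_0(B)$.
\item[(iii)] For all $e>0$ and all $B_{\rm ext}$, we have $\inf\cE_\eps\to\cE_0(B_*)$. If $\cE_\eps(B_\eps)-\inf\cE_\eps\to0$, then $B_\eps$ converges strongly to the solution $B_*$ of~\eqref{eq:maxwell}.
\end{enumerate}
\end{theorem}

\begin{proof}
We first check that
\begin{equation}\label{eq:FTheta}
\cF(B)=\int_0^\infty w(t)\,\Theta_t(B)\rd t\qquad\text{for }B\in\cD .
\end{equation}
Since $A$ is bounded and divergence-free, the stochastic integral in~\eqref{eq:FK} is an It\^o integral, whose absolute value has expectation at most $C(|x-y|+\sqrt t)$. So the kernel of $\re^{-tD^2}-\re^{-tD_0^2}$ is bounded by $C/t$ for $t\le1$. It is bounded by $C$ for $t\ge1$, by the semigroup property. As $w(t)=O(\sqrt t)$ near $0$, the kernel of $T$ is continuous, and $\Tr T$ is the integral of its diagonal~\cite{Brislawn}. By~\eqref{eq:upper}, the positive part of $w(t)(p_t[B](x)-h_t(0))$ is integrable in $(t,x)$. We may thus exchange the integrals, and~\eqref{eq:FTheta} follows. By~\eqref{eq:Theta} and density, $\cF\ge0$ on $L^2_{\rm div}$.

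In (i), the continuity of each $\cF_\eps$ allows us to assume that $B_\eps\in\cD$. The integrand in~\eqref{eq:FTheta} is nonnegative, so Fatou's lemma and Proposition~\ref{prop:lsc} give the result. Point (ii) follows from (b), the continuity of $\cF_0$ and a diagonal argument.

By (ii), $\limsup\,(\inf\cE_\eps)\le\cE_0(B_*)$. Almost minimizers $B_\eps$ are then bounded in $L^2$, because $\cF_\eps\ge0$. By (i), all their weak limit points minimize $\cE_0$. Hence $B_\eps\to B_*$ weakly and $\cE_\eps(B_\eps)\to\cE_0(B_*)$. The lower limit of each of the two terms of $\cE_\eps(B_\eps)$ is at least the corresponding term of $\cE_0(B_*)$, so both converge. In particular $\|B_\eps-B_{\rm ext}\|_{L^2}\to\|B_*-B_{\rm ext}\|_{L^2}$, and the convergence is strong.
\end{proof}

\section{Models without spin}\label{sec:bosons}

We finally take $d=2$ and consider a charged scalar field of mass $m$. If $\tau_0$ denotes the trace per unit area, its vacuum energy is
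\[
e_{\rm bos}(B):=\int_0^\infty\frac{\re^{-tm^2}}{2\sqrt\pi\,t^{3/2}}\Big(\frac1{4\pi t}-\tau_0(\re^{-tH})\Big)\rd t .
\]
For a constant field, $\tau_0(\re^{-tH})=\phi(tb)/(4\pi t)$ with $\phi(s):=s/\sinh s$. According to~\cite{CDD1}, the first gradient correction to $e_{\rm bos}$ is negative when $m$ exceeds about $0.9\sqrt{|b|}$. The next result covers that whole range.

\begin{theorem}\label{th:bosons}
Let $B$ be a smooth periodic field on $\R^2$ with mean $b$. If $m^2\ge|b|/2$, then $e_{\rm bos}(B)\ge e_{\rm bos}(b)$.
\end{theorem}

The function $\phi$ is not concave, and the integration over $t$ is now needed. It enters through the following fact.

\begin{proposition}\label{prop:phi}
Let $0<a<c$, with $a\ge1/2$ or $c\ge2$, and let $W(s):=s^{-1/2}(\re^{-as}-\re^{-cs})$. Then $\int_0^\infty W\phi''\le0$.
\end{proposition}

\begin{proof}
Write $-\phi'(s)=s\re^{-s}q(s)$. With $u=2s$,
\[
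\frac{q(s)}2=\frac{(u-2)\re^{2u}+(u+2)\re^u}{u(\re^u-1)^2}.
\]
The Taylor series of the numerator and of the denominator start at $u^3$. The coefficients of the denominator are positive, and the ratio of the coefficients of $u^n$ is
\[
r_n=1-\frac4n+\frac{3(n-2)}{n(2^{n-1}-2)}.
\]
We have $(r_3,r_4,r_5,r_6)=(\frac16,\frac14,\frac{23}{70},\frac25)$. For $n\ge6$ the last term of $r_n$ is smaller than $\frac4n-\frac4{n+1}$. So $(r_n)$ is increasing, and therefore $q$ is positive and increasing.

Next, $sW'/W=-\frac12-as+(c-a)s/(\re^{(c-a)s}-1)$ is decreasing. Thus $W'$ changes sign once, from positive to negative, at some $s_0$. Two integrations by parts give
\begin{align*}
-\int_0^\infty W\phi''=-\int_0^\infty W'\,s\re^{-s}q\rd s
&\ge q(s_0)\int_0^\infty W\,(1-s)\re^{-s}\rd s\\
&=\sqrt\pi\,q(s_0)\big(g(a)-g(c)\big),
\end{align*}
where $g(y):=(1+y)^{-1/2}-\frac12(1+y)^{-3/2}$. This function increases on $[0,\frac12]$ and decreases afterwards, and $g(2)=5/(6\sqrt3)<g(0)$. Hence $g(a)\ge g(c)$.
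\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bosons}]
For $b=0$ this is the diamagnetic inequality. We may therefore assume $b>0$, so that $m>0$. The operators $H_\pm:=H\mp B$ are the two blocks of $D^2$, hence nonnegative. Left multiplication by functions of $H_+$ and right multiplication by functions of $H_-$ commute on $L^2(\tau_0)$. By the spectral theorem, there is a positive measure $\nu$ on $[0,\infty)^2$ such that
\[
\tau_0\big(u(H_+)v(H_-)\big)=\int u(\lambda)v(\lambda')\rd\nu(\lambda,\lambda')
\]
for nonnegative bounded $u$ and $v$, one of which decays exponentially. We set
\[
\beta:=\frac{\lambda'-\lambda}2,\qquad
\mathrm d\nu_t:=\Big(\int_0^1\re^{-t(1-r)\lambda-tr\lambda'}\rd r\Big)\mathrm d\nu=\frac{\re^{-t\lambda}-\re^{-t\lambda'}}{2t\beta}\rd\nu .
\]
By~\eqref{eq:Jdiag}, the planar versions of the identities~\eqref{eq:identities} read
\[
\int\mathrm d\nu_t=\frac1{4\pi t},\qquad\int\beta\rd\nu_t=\frac b{4\pi t}.
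\]
The Golden--Thompson inequality for semifinite traces~\cite{Ruskai} states that
\[
\tau_0(\re^{-tH})\le\tau_0\big(\re^{-tH_+/2}\re^{-tH_-/2}\big)=\int\phi(t\beta)\rd\nu_t .
\]
Combining these three relations, we obtain
\begin{equation}\label{eq:bos}
e_{\rm bos}(B)-e_{\rm bos}(b)\ge\int_0^\infty\frac{\re^{-tm^2}}{2\sqrt\pi\,t^{3/2}}\int\Gamma_t(\beta)\rd\nu_t\rd t,
\end{equation}
where
\[
\Gamma_t(\beta):=\phi(tb)+t\phi'(tb)(\beta-b)-\phi(t\beta)=-t^2\int_b^\beta(\beta-r)\phi''(tr)\rd r .
\]
We have $|\Gamma_t(\beta)|\le Ct^2(\beta-b)^2$. Since $H_--H_+=2B$, H\"older's inequality gives
\[
\int\beta^2\rd\nu_t=\int_0^1\tau_0\big(B\re^{-t(1-r)H_+}B\re^{-trH_-}\big)\rd r\le C(1+t^{-1}).
\]
So the integral in~\eqref{eq:bos} converges absolutely, and it suffices to show that the integral over $t$ is nonnegative for each $(\lambda,\lambda')$.

The density of $\nu_t$ with respect to $\nu$ is symmetric in $(\lambda,\lambda')$, and $\Gamma_t(\beta)\ge\Gamma_t(|\beta|)$ because $\phi$ is even and $\phi'(tb)<0$. We may thus assume $\beta>0$, the case $\beta=0$ following by continuity. We insert the integral formula for $\Gamma_t$ and substitute $s=tr$. The integral over $t$ becomes a positive superposition, over $r$ between $b$ and $\beta$, of the quantities $-\int W\phi''$ with
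\[
a=\frac{\lambda+m^2}r,\qquad c=\frac{\lambda'+m^2}r .
\]
If $r\le b$, then $a\ge1/2$. If $r\le\beta$, then $c\ge2$. Proposition~\ref{prop:phi} applies in both cases.
\end{proof}

\end{document}
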